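\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{conjecture}{Conjecture}

\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cA{\mathcal A}
\def\cU{\mathcal U}

\begin{document}

\title[Diophantine tuples for general polynomials]{Diophantine tuples for general polynomials and Hilbert's irreducibility theorem on arbitrary grids}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a form of Hilbert's irreducibility theorem, with a power saving, on Cartesian products of arbitrary finite sets of integers. The bound does not depend on the size of the elements, and the hypotheses concern only the branch locus. As a consequence, if $F(x,y)$ is a general polynomial of given positive degrees in $x$ and $y$, then the sets of integers on which $F(a,b)$ is always a square, or always an $\ell$th power, have bounded cardinality.
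\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

A {\it Diophantine tuple} is a set of positive integers in which $ab+1$ is a square for any two distinct elements $a$ and $b$. Baker and Davenport \cite{BD} showed that $120$ is the only number which can be added to $\{1,3,8\}$. Their theorem was carried over to many families, among them the pairs $\{1,b\}$ with $b-1$ prime, treated by He, Pint\'er, Togb\'e and Yang \cite{HPTY}. In 2001, Dujella \cite{D01} found an absolute bound for the size of a Diophantine tuple. In 2019, He, Togb\'e and Ziegler \cite{HTZ} excluded quintuples. Very recently, Dujella, Kazalicki and Slijep\v{c}evi\'c \cite{DKS} proved that all quadruples are regular.

How much of this depends on the polynomial $xy+1$? Let $F\in\ZZ[x,y]$ and $\ell\ge2$. Following B\'erczes, Dujella, Hajdu and Tengely \cite{BDHT}, call a set of integers {\it $(F,\ell)$-Diophantine} if $F(a,b)$ is an $\ell$th power for any two distinct elements $a$ and $b$. Finiteness theorems for such sets are given in \cite{BDHT}. The uniformity conjecture of Caporaso, Harris and Mazur \cite{CHM} predicts more, namely the following.

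\begin{conjecture}
If $F$ is not of the form $f(x)g(y)G(x,y)^\ell$ over $\CC$, then the cardinality of an $(F,\ell)$-Diophantine set is bounded in terms of $F$ and $\ell$.
\end{conjecture}

As far as we know, unconditional bounds have been obtained only for special polynomials, chiefly $F=xy+n$; see \cite{D02,BuD,CY,TY}. For $F=xy+1$ and $\ell\ge3$, Bugeaud and Gyarmati \cite{BG} also showed that $N$ positive integers contain $O(N^{5/3})$ pairs for which $F(a,b)$ is an $\ell$th power. The gap principles behind these results come from explicit identities for shifted products.

In this paper we prove the conjecture for every $F$ which contains the monomial $x^{\deg_xF}y^{\deg_yF}$. The result has nothing to do with powers in particular, and we state it for arbitrary algebraic functions.

Let $r\ge2$, and let $P\in\ZZ[x_1,\dots,x_r,z]$ be absolutely irreducible with $\deg_zP\ge2$. Put
$$
\cS(P)=\{a\in\ZZ^r:\ P(a,z)=0\ \mbox{for some}\ z\in\QQ\}.
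$$
Let $\cK$ be the extension of $\CC(x_1,\dots,x_r)$ generated by a root of $P$. The {\it branch polynomial} $\Delta\in\CC[x_1,\dots,x_r]$ is the product of the irreducible polynomials along which $\cK$ is ramified. We consider two conditions.
\begin{itemize}
\item[(M)] Each variable occurs in some irreducible factor of $\Delta$ which involves at least two variables.
\item[(C)] The {\it corner monomial} $\prod_i x_i^{\deg_{x_i}\Delta}$ occurs in $\Delta$.
\end{itemize}
An {\it $N$-grid} is a set $\cA=A_1\times\dots\times A_r$, where each $A_i$ is any set of at most $N$ integers.

\begin{theorem}\label{thm:1}
Assume {\rm(M)} and {\rm(C)}. Let $\cA$ be an $N$-grid. Then the following bounds hold, with constants depending only on $P$.
\begin{itemize}
\item[(i)] We have $|\cS(P)\cap\cA|\ll N^{r-1/3}$.
\item[(ii)] If $\cK$ is unramified along $x_i=\infty$ for every $i$, then $|\cS(P)\cap\cA|\ll N^{r-1/2}$.
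\item[(iii)] If, in addition, $\deg_zP\ge3$ and $\CC(x_j:j\ne i)$ is algebraically closed in $\cK$ for every $i$, then $|\cS(P)\cap\cA|\ll N^{r-1}$.
\end{itemize}
\end{theorem}

When the $A_i$ are intervals, a power saving is the classical quantitative form of Hilbert's theorem, see \cite[Chapter~3]{Se}. The point here is that the $A_i$ may be arbitrarily sparse. For $r=1$ no such statement is possible, since one may choose $A_1\subset\cS(P)$. The example $P=z^2-x_1x_2$ shows that (M) cannot be omitted.

\begin{corollary}\label{cor:1}
Let $F$ and $\ell$ be as in the Conjecture, and assume that $x^{\deg_xF}y^{\deg_yF}$ occurs in $F$. Then $F$ is an $\ell$th power at only $O_{F,\ell}(N^{5/3})$ points of any $N$-grid. In particular, the Conjecture holds for $F$.
\end{corollary}

For products lying in the value set of a polynomial we get a complete answer. The problem of Diophantus corresponds to $f(z)=z^2-1$.

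\begin{corollary}\label{cor:2}
Let $f\in\ZZ[z]$ have degree at least $2$. Then $\min\{|A|,|B|\}$ is bounded over all $A,B\subset\ZZ$ with $AB\subset f(\QQ)$ if and only if $f$ has at least two distinct complex roots. In that case any $N$-grid contains only $O_f(N^{5/3})$ pairs $(a,b)$ with $ab\in f(\QQ)$.
\end{corollary}

\begin{corollary}\label{cor:3}
Let $P$ be absolutely irreducible, of degree $\nu\ge3$ in $z$ and $m_i\ge1$ in $x_i$. Assume that its discriminant with respect to $z$ is squarefree and contains the monomial $\prod_ix_i^{(2\nu-2)m_i}$, and that each irreducible factor of the discriminant involves all the $x_i$. Then $P(a,z)$ is irreducible over $\QQ$ for all but $O_P(N^{r-1})$ points $a$ of any $N$-grid. Its Galois group is $S_\nu$ for all but $O_P(N^{r-1/2})$ of them.
\end{corollary}

The hypotheses of Corollary~\ref{cor:3} hold for a general $P$ of the given degrees. Indeed, they are Zariski open, and they are satisfied by $f(z)+x_1^{m_1}\cdots x_r^{m_r}g(z)$ for general $f$ and $g$ of degree $\nu$. Here we may take $f(0)=0$, and then the hyperplane $x_1=0$ shows that the exponent $r-1$ is best possible.

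Finally, let $r=2$ and drop condition (C). Call $\rho>0$ a {\it critical slope} if the complex curve $\Delta(x,y)=0$ has an arc on which $x\to\infty$ and $|y|\asymp|x|^\rho$. There are finitely many critical slopes, and (C) says that there are none. A pair $(a,b)$ with $|a|,|b|\ge2$ is {\it $\delta$-critical} if
$$
\frac{\rho}{1+\delta}\le\frac{\log|b|}{\log|a|}\le(1+\delta)\rho
$$
for some critical slope $\rho$.

\begin{theorem}\label{thm:2}
Let $r=2$, assume {\rm(M)}, and let $0<\delta\le1$. There is $\eta=\eta(P,\delta)>0$ such that any $N$-grid contains only $O_{P,\delta}(N^{2-\eta})$ points of $\cS(P)$ which are not $\delta$-critical.
\end{theorem}

We cannot handle the critical pairs, so the Conjecture is not settled in full. In particular, the case $F=x+y$, $\ell=2$, which is a problem of Erd\H{o}s and Moser, is left open. Also, our constants depend on the coefficients, so we do not get a bound for $F=xy+n$ that is independent of $n$.

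The proofs rest on a uniform bound for integral points on curves (Proposition~\ref{pro:2}). As in \cite{D02}, very large solutions and solutions of intermediate size are treated separately. For the former we use the method of Corvaja and Zannier \cite{CZ02,CZ03}. For the latter, the explicit identities are replaced by an interpolation determinant in the manner of Bombieri and Pila \cite{BP}; other interpolation determinants are the main tool of \cite{DKS}. The final count is that of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}.

\section{The system of algebraic functions}\label{sec:2}

For $H\ge2$, let $\cP(d,H)$ be the set of polynomials $Q\in\ZZ[y,z]$ which are monic in $z$, have total degree at most $d$, and have coefficients at most $H$ in absolute value. For such $Q$,
\begin{equation}\label{eq:root}
Q(y,z)=0,\quad |y|\ge1\qquad\Longrightarrow\qquad |z|\le(d+2)H|y|^d.
\end{equation}

Consider an annulus $R_1<|y|<R_2$, where $1\le R_1<R_2\le\infty$, and write $y=\exp(u)$. A {\it branch} of $Q$ on the annulus is a holomorphic function $\varphi$ on the strip $\log R_1<\operatorname{Re}u<\log R_2$ with $Q(y,\varphi)=0$. For real $b$ with $R_1<b<R_2$, we write $\varphi(b)$ for its value at the real point $u=\log b$. Fields generated by branches are taken inside the field of meromorphic functions on the strip.

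A positive integer $q$ is a {\it period} of $\varphi$ if $\varphi$ is invariant under $u\mapsto u+2\pi iq$. In that case $\varphi$ is a holomorphic function of $w=\exp(u/q)$. The translates of $\varphi$ by multiples of $2\pi i$ are conjugates of $\varphi$ over $\CC(y)$. Hence the least period $q$ exists and satisfies
\begin{equation}\label{eq:period}
q\le[\CC(y,\varphi):\CC(y)]\le d.
\end{equation}
In particular, $d!$ is always a period.

\begin{lemma}\label{lem:zeros}
Let $\varphi_1,\dots,\varphi_k$ be branches of $Q_1,\dots,Q_k\in\cP(d,H)$ on the same annulus. Let $g$ be a polynomial in $y,\varphi_1,\dots,\varphi_k$ of total degree at most $m$, with complex coefficients. If the function $g$ is not identically zero, then $g(b)=0$ for at most $md^{k+1}$ values of $b$.
\end{lemma}

\begin{proof}
The function $g$ is integral over $\CC[y]$ and has degree at most $d^k$ over $\CC(y)$. The constant term of its minimal polynomial is a nonzero element of $\CC[y]$, and it vanishes wherever $g$ does. By \eqref{eq:root}, every conjugate of $g$ is $O(|y|^{dm})$ as $y\to\infty$. So this constant term has degree at most $dm\cdot d^k$.
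\end{proof}

Let $h$ denote the absolute logarithmic height.

\begin{lemma}\label{lem:height}
Let $\varphi$ be a branch of $Q\in\cP(d,H)$ on $|y|>R$, with period $q$. Then $y^{-d}\varphi=\sum_{j\ge0}\gamma_jw^{-j}$, where
$$
[\QQ(\gamma_0,\dots,\gamma_j):\QQ]\le d^{j+1},\qquad h(\gamma_j)\ll_{d,q,j}\log H.
$$
\end{lemma}

\begin{proof}
The expansion exists because $y^{-d}\varphi$ is bounded, by \eqref{eq:root}. We use induction on $j$. The expression
$$
Q\Bigl(w^q,\ w^{qd}\Bigl(\sum_{i<j}\gamma_iw^{-i}+Zw^{-j}\Bigr)\Bigr)
$$
is a nonzero Laurent polynomial in $w$, whose coefficients are polynomials in $Z$. Let $\Phi(Z)w^s$ be its term of highest degree in $w$. Substitute $Z=\sum_{i\ge j}\gamma_iw^{j-i}$, divide by $w^s$, and let $w\to\infty$. This gives $\Phi(\gamma_j)=0$.

Now $\Phi\ne0$ and $\deg\Phi\le d$. The coefficients of $\Phi$ are polynomials of degree at most $d$ in $\gamma_0,\dots,\gamma_{j-1}$, with integer coefficients of size $O_{d,j}(H)$. Both assertions follow.
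\end{proof}

We return to $P$. Let $\nu=\deg_zP$, and let $p$ be the coefficient of $z^\nu$. There is a polynomial $\widetilde P$ with integer coefficients, monic in $z$, such that $\widetilde P(x_1,\dots,x_r,pz)=p^{\nu-1}P$. It defines the same field $\cK$, and $\cS(P)\subset\cS(\widetilde P)$. So in proving Theorems~\ref{thm:1} and~\ref{thm:2} we assume that {\it $P$ is monic in $z$}. For $a\in\ZZ^r$, every rational root of $P(a,z)$ is then an integer.

Write $x=(x_1,\dots,x_{r-1})$ and $y=x_r$. By (M), we can fix an irreducible factor $\Delta_0$ of $\Delta$ which involves $y$ and at least one other variable.

\begin{lemma}\label{lem:special}
There is a nonzero $E\in\CC[x]$ with the following property. Let $a\in\ZZ^{r-1}$ and $E(a)\ne0$, and take an annulus containing no zero of $\Delta(a,y)$. Then $P(a,y,z)$ is a product of factors $z-\varphi$, where each $\varphi$ is a branch on this annulus. Moreover, each $\varphi$ satisfies the following.
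\begin{itemize}
\item[(1)] The extension $\CC(y,\varphi)/\CC(y)$ is unramified over all finite points with $\Delta(a,y)\ne0$. It is ramified over some zero of $\Delta_0(a,y)$.
\item[(2)] If $\cK$ is unramified along $y=\infty$ and the annulus is unbounded, then $\varphi$ has period $1$.
\item[(3)] If $\CC(x)$ is algebraically closed in $\cK$, then $[\CC(y,\varphi):\CC(y)]=\deg_zP$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\pi:V\to\CC^{r-1}\times\PP^1$ be the normalization of $\CC^{r-1}\times\PP^1$ in $\cK$. Let $V_a$ be the fibre over $a$ of the proper map $V\to\CC^{r-1}$, and let $V\to V'\to\CC^{r-1}$ be the Stein factorization of this map.

The singular locus of $V$ has dimension at most $r-2$. By generic smoothness, we can therefore choose $E$ so that $V\to\CC^{r-1}$ is smooth over $E\ne0$. We can also require, for $E(a)\ne0$, that $\Delta(a,y)$ has degree $\deg_y\Delta$ and that the discriminant of $P(a,y,z)$ with respect to $z$ is not the zero polynomial.

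Let $E(a)\ne0$. Then $V_a$ is a smooth curve, and its irreducible components are the fibres of $V\to V'$ over the points above $a$. Over the affine points where the discriminant is nonzero, $V$ coincides with the hypersurface $P=0$. So the components of $V_a$ are the smooth models of the irreducible factors of $P(a,y,z)$. Under the hypothesis of (3) we have $V'=\CC^{r-1}$, so $V_a$ is irreducible. This proves (3).

By smoothness, the map $y:V_a\to\PP^1$ is ramified at a point exactly when the Jacobian of $\pi$ vanishes there, that is, when the point lies on the ramification divisor of $\pi$. Hence this map is unramified over the finite points with $\Delta(a,y)\neq0$. Under the hypothesis of (2) it is also unramified over $\infty$, because the closure of $\Delta=0$ does not contain $(a,\infty)$. This proves (2) and the first part of (1). The unramified covering of the annulus becomes trivial over the strip, and $z$ is regular on $V$ away from $y=\infty$. This gives the factorization of $P(a,y,z)$.

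Finally, the ramification divisor has a component $W$ above $\Delta_0=0$. Since $\Delta_0$ involves $y$, the variety $W$ dominates $\CC^{r-1}$. So the proper map $W\to V'$ is surjective, and $W$ meets every component of $V_a$. At a point of intersection, $y$ is ramified and its value is a zero of $\Delta_0(a,y)$. This proves the rest of (1).
\end{proof}

Let $x'$ be a second set of $r-1$ variables, and put
$$
\Theta(x,x')=\operatorname{Res}_y\bigl(\Delta_0(x,y),\Delta(x',y)\bigr).
$$
The irreducible polynomial $\Delta_0(x,y)$ involves $x$, so it does not divide $\Delta(x',y)$. Hence $\Theta\ne0$. We say that $a_1,\dots,a_k\in\ZZ^{r-1}$ are {\it separated} if $E(a_i)\ne0$ for all $i$ and $\Theta(a_i,a_j)\ne0$ for all $i\ne j$.

\begin{lemma}\label{lem:degree}
Let $a_1,\dots,a_k$ be separated. Let $\varphi_i$ be a branch of $P(a_i,y,z)$ on an annulus which contains no zero of any $\Delta(a_j,y)$. Then
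\begin{equation}\label{eq:tower}
\varphi_j\notin\CC(y,\varphi_1,\dots,\varphi_{j-1}),\qquad 1\le j\le k.
\end{equation}
If $q$ is the least period of $\varphi_1$, then
$$
[\CC(y,\varphi_1,\dots,\varphi_k):\CC(y)]\ge2^{k-1}\max\{2,q\}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:special}(1), the field $\CC(y,\varphi_j)$ is ramified over a zero $\beta$ of $\Delta_0(a_j,y)$. For $i<j$ we have $\Delta(a_i,\beta)\ne0$. So the fields $\CC(y,\varphi_i)$ with $i<j$ are unramified over $\beta$, and so is their compositum. This gives \eqref{eq:tower}. The bound for the degree follows from \eqref{eq:tower} and \eqref{eq:period}.
\end{proof}

\section{Gap principle}\label{sec:3}

Given branches $\varphi_1,\dots,\varphi_k$, we call a positive integer $b$ in their annulus a {\it solution} if $\varphi_1(b),\dots,\varphi_k(b)$ are all integers. In this section we show that an interval $[X,X^{1+\kappa}]$ far from the branch points contains few solutions.

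\begin{lemma}\label{lem:det}
Let $0<\theta\le1/2$. Suppose that $|\alpha_{ij}|\le U\theta^j$ and $|\beta_{js}|\le1$ for $1\le i,s\le n$ and $j\ge0$. Then
$$
\Bigl|\det\Bigl(\sum_{j\ge0}\alpha_{ij}\beta_{js}\Bigr)_{i,s}\Bigr|\le(n!)^2(2U)^n\theta^{n(n-1)/2}.
$$
\end{lemma}

\begin{proof}
By linearity in the rows, the determinant equals
$$
\sum_{j_1,\dots,j_n}\alpha_{1j_1}\cdots\alpha_{nj_n}\det(\beta_{j_is})_{i,s}.
$$
The last determinant is at most $n!$ in absolute value, and it vanishes unless the $j_i$ are distinct. The sum of $\theta^{j_1+\dots+j_n}$ over distinct $j_i$ is $n!\,\theta^{n(n-1)/2}\prod_{i=1}^n(1-\theta^i)^{-1}$.
\end{proof}

We first treat an unbounded annulus. Let $0<\varepsilon\le1$. Let $\varphi_1,\dots,\varphi_k$ be branches on $|y|>R$ of polynomials in $\cP(d,H)$, with a common period $q$. Assume that
\begin{equation}\label{eq:Dq}
D=[\CC(y,\varphi_1,\dots,\varphi_k):\CC(y)]>2q.
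\end{equation}
Note that $q<D\le d^k$. In this setting, all constants depend only on $d$, $k$ and $\varepsilon$.

Choose a basis $\omega_1=1,\omega_2,\dots,\omega_D$ of the field in \eqref{eq:Dq} over $\CC(y)$, consisting of monomials of degree less than $d$ in each $\varphi_i$. Put
$$
m=kd^2,\qquad \kappa=\frac1{8q}.
$$
By \eqref{eq:root}, we have $|\omega_l|\ll(H|y|)^m$. By \eqref{eq:Dq},
$$
(1-\kappa)\frac{D}{2q}\ge(1-\kappa)(1+4\kappa)\ge1+2\kappa.
$$
So there is an integer $M$ with $2\le M\ll1$ such that the numbers $n=MD$ and $L=M+m$ satisfy
\begin{equation}\label{eq:M}
(1+\kappa)L+\frac m\varepsilon+1\le(1-\kappa)\frac{n-1}{2q}.
\end{equation}

Let $g_1,\dots,g_n$ be the functions $y^t\omega_l$, where $0\le t<M$ and $1\le l\le D$. They are linearly independent over $\CC$. For every solution $b$ we have
$$
\mathbf g(b)=(g_1(b),\dots,g_n(b))\in\ZZ^n.
$$
By Lemma~\ref{lem:zeros},
\begin{equation}\label{eq:subspace}
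\mbox{a proper subspace of $\QQ^n$ contains $\mathbf g(b)$ for only $O(1)$ solutions $b$.}
\end{equation}
The function $y^{-L}g_i$ is $O(H^m)$ on $|w|>R^{1/q}$. By Cauchy's inequality we get, uniformly in $j$,
\begin{equation}\label{eq:expansion}
g_i=y^L\sum_{j\ge0}\gamma_{ij}w^{-j},\qquad|\gamma_{ij}|\ll H^mR^{j/q}.
\end{equation}

\begin{lemma}\label{lem:gap}
Assume \eqref{eq:Dq}. If $X\ge\max\{H^\varepsilon,R^{8q}\}$, then $[X,X^{1+\kappa}]$ contains only $O(1)$ solutions.
\end{lemma}

\begin{proof}
We may assume that $X$ exceeds a large constant. As $R\le X^\kappa$, we have
$$
\theta=(R/X)^{1/q}\le X^{-(1-\kappa)/q}\le1/2.
$$
Let $b_1,\dots,b_n$ be solutions in the interval. By \eqref{eq:expansion}, we have $g_i(b_s)=\sum_j\alpha_{ij}\beta_{js}$ with
$$
\alpha_{ij}=\gamma_{ij}X^{(1+\kappa)L-j/q},\qquad
\beta_{js}=\Bigl(\frac{b_s}{X^{1+\kappa}}\Bigr)^{L}\Bigl(\frac X{b_s}\Bigr)^{j/q}.
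$$
Lemma~\ref{lem:det} applies with $U\ll X^{(1+\kappa)L+m/\varepsilon}$. Together with \eqref{eq:M}, it gives $|\det(g_i(b_s))|\ll X^{-n}$. This determinant is an integer, so it is zero. Hence the vectors $\mathbf g(b)$ of all solutions in the interval span a proper subspace, and we apply \eqref{eq:subspace}.
\end{proof}

For Theorem~\ref{thm:2} we also need bounded annuli. Here more functions are required.

\begin{proposition}\label{pro:1}
Let $0<\varepsilon\le1$ and $0<\tau\le1/2$, and let $k$ satisfy
\begin{equation}\label{eq:k}
\tau(2^k-1)>4\,d!\,k\,(2d+1/\varepsilon).
\end{equation}
Let $X\ge H^\varepsilon$. Let $\varphi_1,\dots,\varphi_k$ be branches on $X^{1-\tau}<|y|<X^{1+2\tau}$ of polynomials in $\cP(d,H)$, and assume \eqref{eq:tower}. Then the number of solutions in $[X,X^{1+\tau}]$ is bounded in terms of $d,k,\varepsilon$ and $\tau$.
\end{proposition}

\begin{proof}
Again we may assume that $X$ is large. In this proof put $q=d!$ and $n=2^k$, and let $g_1,\dots,g_n$ be the products of the $\varphi_i$ over all subsets of $\{1,\dots,k\}$. They are linearly independent by \eqref{eq:tower}. By \eqref{eq:root}, they are bounded on the annulus by some $U\ll X^{k(2d+1/\varepsilon)}$.

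Write $g_i=\sum_{j\in\ZZ}\gamma_{ij}w^j$. Cauchy's inequality gives
$$
|\gamma_{ij}|\le UX^{-(1+2\tau)j/q}\quad(j\ge0),\qquad
|\gamma_{ij}|\le UX^{-(1-\tau)j/q}\quad(j<0).
$$
Put $X_j=X^{1+\tau}$ for $j\ge0$ and $X_j=X$ for $j<0$. For solutions $b_1,\dots,b_n$ in the interval we have
$$
g_i(b_s)=\sum_{j\in\ZZ}\gamma_{ij}X_j^{j/q}\cdot(b_s/X_j)^{j/q}.
$$
In each term, the first factor is at most $UX^{-\tau|j|/q}$ in absolute value, and the second is at most $1$.

List the integers in the order $0,1,-1,2,-2,\dots$, numbering from $0$. Then $j$ receives a number at most $2|j|$. So Lemma~\ref{lem:det} applies with $\theta=X^{-\tau/(2q)}$, and gives
$$
|\det(g_i(b_s))|^{1/n}\ll X^{k(2d+1/\varepsilon)-\tau(n-1)/(4q)}.
$$
The exponent is negative by \eqref{eq:k}, so the integer $\det(g_i(b_s))$ is zero. Hence some nonzero linear combination of the $g_i$ vanishes at all solutions in the interval. Lemma~\ref{lem:zeros} finishes the proof.
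\end{proof}

\section{Linear forms and large solutions}\label{sec:4}

We use Schmidt's quantitative Subspace Theorem \cite{Sch} in the following form; see also \cite{Ev}. Here $|\mathbf x|$ is the Euclidean norm, and $H(\Lambda)$ is the absolute multiplicative height of the coefficient vector of $\Lambda$, taken with Euclidean norms at the infinite places.

\begin{lemma}\label{lem:Schmidt}
Let $\Lambda_0,\dots,\Lambda_{n-1}$ be linearly independent linear forms in $n$ variables, with coefficients in a number field $K\subset\CC$, and let $0<\sigma<1$. There is a number $t$, depending only on $n$, $[K:\QQ]$ and $\sigma$, such that the vectors $\mathbf x\in\ZZ^n$ with
$$
|\Lambda_0(\mathbf x)\cdots\Lambda_{n-1}(\mathbf x)|<|\det(\Lambda_0,\dots,\Lambda_{n-1})|\,|\mathbf x|^{-\sigma}
$$
and
$$
|\mathbf x|>\max\{(n!)^{8/\sigma},H(\Lambda_0),\dots,H(\Lambda_{n-1})\}
$$
lie in a union of at most $t$ proper subspaces of $\QQ^n$.
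\end{lemma}

\begin{proposition}\label{pro:2}
Let $0<\varepsilon\le1$. Let $\varphi_1,\dots,\varphi_k$ be branches on $|y|>R$ of polynomials in $\cP(d,H)$, with a common period $q$, and assume \eqref{eq:Dq}. Then the number of solutions
$$
b\ge\max\{H^\varepsilon,R^{8q}\}
$$
is bounded in terms of $d$, $k$ and $\varepsilon$ only.
\end{proposition}

\begin{proof}
We keep the notation introduced before Lemma~\ref{lem:gap}. The constants $c_1,c_2,c_3$ below are positive and depend only on $d,k,\varepsilon$.

Each $y^{-L}g_i$ is a monomial of bounded degree in $w^{-1}$ and the functions $y^{-d}\varphi_l$. By Lemma~\ref{lem:height}, the numbers $\gamma_{ij}$ in \eqref{eq:expansion} with $j<n$ therefore lie in a number field $K$ of bounded degree, and they satisfy $h(\gamma_{ij})\ll\log H$. For $0\le s<n$ put
$$
W_s=\Bigl\{\lambda\in K^n:\ \sum_{i=1}^n\lambda_i\gamma_{ij}=0\ \mbox{ for all } j<s\Bigr\}.
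$$
We have $\dim W_s\ge n-s$. By Cramer's rule, $W_s$ has a basis whose entries have logarithmic height $O(\log H)$. For $s=n-1,n-2,\dots,0$ in turn, choose a vector of this basis which is independent of the $n-1-s$ vectors already chosen. Let $\Lambda_s$ be the linear form with this coefficient vector.

The coefficients of $\Lambda_s$ are at most $H^{c_1}$ in absolute value, and $H(\Lambda_s)\le H^{c_1}$. The determinant of the forms is a nonzero element of $K$ of logarithmic height $O(\log H)$. So Liouville's inequality gives
\begin{equation}\label{eq:Liouville}
|\det(\Lambda_0,\dots,\Lambda_{n-1})|\ge H^{-c_2}.
\end{equation}

Let $b\ge\max\{H^\varepsilon,R^{8q}\}$ be a solution which exceeds a large constant. Then $\theta=(R/b)^{1/q}\le b^{-(1-\kappa)/q}\le1/2$. By \eqref{eq:expansion} and the definition of $W_s$,
$$
|\Lambda_s(\mathbf g(b))|\ll H^{c_1+m}\,b^L\sum_{j\ge s}\theta^j\ll H^{c_1+m}\,b^L\theta^s.
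$$
Multiplying these bounds and using \eqref{eq:M}, we obtain
\begin{equation}\label{eq:product}
\prod_{s=0}^{n-1}|\Lambda_s(\mathbf g(b))|\ll H^{n(c_1+m)}\,b^{-n}.
\end{equation}
Since $y$ is one of the $g_i$, we also have
$$
b\le|\mathbf g(b)|\ll b^{L+m/\varepsilon}.
$$

Put $\sigma=1/(L+m/\varepsilon)$, so that $|\mathbf g(b)|^{-\sigma}\gg b^{-1}$. Recall that $n\ge2$ and $H\ge2$. By \eqref{eq:Liouville} and \eqref{eq:product}, there is $c_3$ such that $\mathbf x=\mathbf g(b)$ satisfies both inequalities of Lemma~\ref{lem:Schmidt} whenever $b\ge H^{c_3}$. By that lemma and \eqref{eq:subspace}, there are only $O(1)$ such solutions.

It remains to consider the range $\max\{H^\varepsilon,R^{8q}\}\le b<H^{c_3}$. If it is not empty, it is covered by at most $1+\log(c_3/\varepsilon)/\log(1+\kappa)$ intervals to which Lemma~\ref{lem:gap} applies. The proposition follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:1} and~\ref{thm:2}}\label{sec:5}

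We will repeatedly use the elementary fact that a nonzero polynomial of degree $t$ in $s$ variables has at most $tN^{s-1}$ zeros in a product of $s$ sets with at most $N$ elements each. In this section $d$ is the total degree of $P$, and constants may depend on $P$.

\begin{lemma}\label{lem:count}
Consider a bipartite graph between sets $\cU$ and $B$, where $|\cU|\ll N^{r-1}$ and $|B|\le N$. Fix $k\ge1$. Assume that all but $O(N^{k(r-1)-1})$ of the tuples in $\cU^k$ have only $O(1)$ common neighbours. Then the graph has $O(N^{r-1/k})$ edges.
\end{lemma}

\begin{proof}
Each exceptional tuple has at most $N$ common neighbours. Hence $\sum_{b\in B}(\deg b)^k\ll N^{k(r-1)}$. By H\"older's inequality, $\sum_{b\in B}\deg b\ll N^{1-1/k}N^{r-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
The hypotheses are preserved by permutations and sign changes of the variables. So it suffices to count the points $(a,b)\in\cS(P)\cap\cA$, where $a\in\ZZ^{r-1}$, for which $b\ge\|a\|$. Here $\|a\|$ is the maximum norm.

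By (C), as all the coordinates of $x$ tend to infinity, the polynomial
$$
\Delta(x,y)\Big/\prod_{i<r}x_i^{\deg_{x_i}\Delta}
$$
tends to a polynomial in $y$ of degree exactly $\deg_y\Delta$. Hence there are constants $R\ge2$ and $T$ such that all zeros of $\Delta(a,y)$ lie in $|y|\le R$, whenever all coordinates of $a$ are at least $T$ in absolute value. This is the only use of (C). We enlarge $T$ so that $T\ge R^{8d}$, and so that
\begin{equation}\label{eq:H}
P(a,y,z)\in\cP(d,\|a\|^{d+1})\qquad\mbox{for }\|a\|\ge T.
\end{equation}

We discard the $O(N^{r-1})$ points of $\cA$ for which $E(a)=0$ or some coordinate of $a$ is less than $T$ in absolute value. For $1\le q\le d$, let $\cU_q$ be the set of pairs $(a,\varphi)$, where $a$ is one of the remaining points of $A_1\times\dots\times A_{r-1}$ and $\varphi$ is a branch of $P(a,y,z)$ on $|y|>R$ with least period $q$. Then $|\cU_q|\le dN^{r-1}$. Join $(a,\varphi)$ to $b\in A_r$ if
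$$
b\ge\|a\|\qquad\mbox{and}\qquad\varphi(b)\in\ZZ.
$$
By the factorization in Lemma~\ref{lem:special}, each point which is still to be counted gives an edge in one of these $d$ graphs.

Fix $q$ and $k\le3$. As $\Theta\ne0$, the points $a_1,\dots,a_k$ are separated for all but $O(N^{k(r-1)-1})$ tuples $((a_i,\varphi_i))_{i\le k}\in\cU_q^k$. Take a tuple for which they are separated. Put
$$
H=\max_i\|a_i\|^{d+1},\qquad\varepsilon=\frac1{d+1}.
$$
Every common neighbour $b$ is a solution with $b\ge H^\varepsilon\ge T\ge R^{8q}$. By \eqref{eq:H} and Proposition~\ref{pro:2}, there are only $O(1)$ common neighbours, provided that \eqref{eq:Dq} holds. We check this condition in the three cases.

\vspace{2mm}

{\bf Case (i):} Take $k=3$. Lemma~\ref{lem:degree} gives $D\ge4q$.

\vspace{2mm}

{\bf Case (ii):} Take $k=2$. We have $q=1$ by Lemma~\ref{lem:special}(2), and $D\ge4$ by Lemma~\ref{lem:degree}.

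\vspace{2mm}

{\bf Case (iii):} Take $k=1$. Again $q=1$, and $D=\deg_zP\ge3$ by Lemma~\ref{lem:special}(3).

\vspace{2mm}

In each case Lemma~\ref{lem:count} bounds the number of edges by $O(N^{r-1/k})$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Constants may now also depend on $\delta$. Interchanging $x$ and $y$ replaces the critical slopes by their inverses, and sign changes preserve them. So we may again restrict ourselves to pairs with $b\ge|a|$. Discarding $O(N)$ pairs, we may assume that $|a|\ge T$ for a large constant $T$, so that $E(a)\neq0$ and \eqref{eq:H} holds.

Consider the Puiseux expansions at $x=\infty$ of the roots of $\Delta(x,y)$. They show that, if $T$ is large enough, every zero $\beta$ of $\Delta(a,y)$ satisfies
\begin{equation}\label{eq:beta}
|\beta|\le|a|^{1/8}\qquad\mbox{or}\qquad|a|^{\rho(1-\delta/8)}\le|\beta|\le|a|^{\rho(1+\delta/8)}
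\end{equation}
for some critical slope $\rho$. Suppose that $(a,b)$ is not $\delta$-critical. Then for each $\rho$ we have either $|a|^\rho<b^{1/(1+\delta)}\le b^{1-\delta/2}$ or $|a|^\rho>b^{1+\delta}$. By \eqref{eq:beta},
\begin{equation}\label{eq:free}
\Delta(a,y)\ne0\qquad\mbox{for}\quad b^{1-\delta/4}\le|y|\le b^{1+\delta/4}.
\end{equation}

Put $\tau=\delta/16$, $\varepsilon=1/(d+1)$ and $q=d!$. Fix $k$ satisfying \eqref{eq:k}; then also $2^k>2q$. Join $a\in A_1$ to $b\in A_2$ if $b\ge|a|\ge T$, the pair $(a,b)$ lies in $\cS(P)$, and it is not $\delta$-critical. Let $a_1,\dots,a_k\in A_1$ be separated, with all $|a_i|\ge T$. Put $a_*=\max|a_i|$ and $H=a_*^{d+1}$. By \eqref{eq:beta}, all zeros of all the $\Delta(a_i,y)$ lie in $|y|\le R$, where $R=a_*^{c}$ for a constant $c\ge1$. We bound the number of common neighbours $b$.

First let $b\ge R^{8q}$. By Lemma~\ref{lem:special}, $b$ is a solution for one of at most $d^k$ choices of branches on $|y|>R$. For each choice, Lemma~\ref{lem:degree} gives $D\ge2^k>2q$. So there are only $O(1)$ such $b$, by Proposition~\ref{pro:2}.

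The range $a_*\le b<R^{8q}$ is covered by $O(1)$ intervals $[X,X^{1+\tau}]$ with $X\ge a_*=H^\varepsilon$. Suppose that one of them contains a common neighbour $b$. Then
$$
b^{1-\delta/4}\le X^{(1+\tau)(1-4\tau)}\le X^{1-\tau},\qquad b^{1+\delta/4}\ge X^{1+2\tau}.
$$
By \eqref{eq:free}, no $\Delta(a_i,y)$ has a zero in $X^{1-\tau}<|y|<X^{1+2\tau}$. Hence every common neighbour in the interval is a solution for one of at most $d^k$ choices of branches on this annulus. By Lemma~\ref{lem:degree} and Proposition~\ref{pro:1}, there are only $O(1)$ of them.

Thus every separated tuple has $O(1)$ common neighbours. Only $O(N^{k-1})$ tuples are not separated, so Lemma~\ref{lem:count} proves the theorem with $\eta=1/k$.
\end{proof}

\section{Proof of the corollaries}\label{sec:6}

The coefficient of the corner monomial in a product is the product of the corresponding coefficients of the factors. So if a polynomial contains its corner monomial, then the same is true for each of its divisors.

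\begin{proof}[Proof of Corollary~\ref{cor:1}]
By hypothesis, $F$ has an irreducible factor $F_0\in\CC[x,y]$ which involves both variables and whose multiplicity is not divisible by $\ell$. Let $s$ be the greatest common divisor of $\ell$ and the multiplicities of all the irreducible factors of $F$. Then $F=cG^s$ with $c\in\QQ^*$ and $G\in\QQ[x,y]$, and $\ell'=\ell/s\ge2$.

The equation $F(a,b)=0$ has $O(N)$ solutions in the grid. If $F(a,b)=v^\ell\ne0$, then $v^{\ell'}=c'G(a,b)$, where $c'$ is one of at most two rational numbers with $c'^s=c$. The polynomial $z^{\ell'}-c'G$ is absolutely irreducible, because no prime factor of $\ell'$ divides all the multiplicities in $G$. Its branch polynomial divides $F$ and is divisible by $F_0$. So (M) and (C) hold, and after clearing denominators we can apply Theorem~\ref{thm:1}(i).

For an $(F,\ell)$-Diophantine set with $N$ elements we get $N(N-1)/2\ll N^{5/3}$, so $N$ is bounded.
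\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2}]
Let $\nu=\deg f$. If $f=c(z-\alpha)^\nu$, then $\alpha\in\QQ$ and $(cu^\nu)v^\nu=f(\alpha+uv)$ for all integers $u$ and $v$. So $A$ and $B$ can both be infinite.

Now let $f$ have $s\ge2$ distinct roots. Counted with multiplicity, only $\nu-s$ of the $\nu-1$ zeros of $f'$ are roots of $f$. So $f$ has a critical value $\gamma_0\ne0$. The polynomial $f(z)-xy$ is absolutely irreducible. Its branch polynomial is divisible by $xy-\gamma_0$, and it divides the product of the $xy-\gamma$ over all critical values $\gamma$. So (M) and (C) hold, and Theorem~\ref{thm:1}(i) gives the bound $O(N^{5/3})$. If $AB\subset f(\QQ)$ and both sets have at least $N$ elements, then $N^2\ll N^{5/3}$, so $N$ is bounded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3}]
Let $\Omega$ be the splitting field of $P$ over $\CC(x_1,\dots,x_r)$. Regard $P$ as a binary form of degree $\nu$, whose coefficients are forms of multidegree $(m_1,\dots,m_r)$ on $(\PP^1)^r$. By hypothesis, its discriminant does not vanish identically on any divisor $x_i=\infty$. So $\Omega$ is ramified only along the factors of the discriminant. As these factors are simple, each inertia group is generated by a transposition.

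Since $(\PP^1)^r$ is smooth and simply connected, every nontrivial subextension $\cK'$ of $\Omega$ is ramified along some factor of the discriminant. This has three consequences.

First, the Galois group of $\Omega$ is generated by transpositions. Being transitive, it equals $S_\nu$. The Galois group of $P$ over $\QQ(x_1,\dots,x_r)$ is then also $S_\nu$.

Second, every such $\cK'$ satisfies (M), (C) and the hypothesis of Theorem~\ref{thm:1}(ii).

Third, each field $\CC(x_j:j\ne i)$ is algebraically closed in $\Omega$. Otherwise, adjoining $x_i$ to its algebraic closure in $\Omega$ would give a nontrivial subextension whose branch polynomial does not involve $x_i$.

Let $\Gamma$ be a proper subgroup of $S_\nu$. Its fixed field in the splitting field over $\QQ(x_1,\dots,x_r)$ is defined by an absolutely irreducible polynomial $P_\Gamma$ with integer coefficients, of degree $[S_\nu:\Gamma]$ in $z$. For $a$ outside a fixed hypersurface, $P(a,z)$ is separable of degree $\nu$, and if its Galois group lies in a conjugate of $\Gamma$, then $a\in\cS(P_\Gamma)$; see \cite[Section~3.3]{Se}. The hypersurface contains $O(N^{r-1})$ points of the grid.

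Applying Theorem~\ref{thm:1}(ii) to every $P_\Gamma$ proves the assertion on the Galois group. If $P(a,z)$ is reducible, we may take $\Gamma=S_j\times S_{\nu-j}$ with $0<j<\nu$. The index is then $\binom\nu j\ge3$, so Theorem~\ref{thm:1}(iii) gives the bound $O(N^{r-1})$.
\end{proof}

\end{document}
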